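# Bubble trees are tame: the Simon–Lin and Topping conjectures for analytic targets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the harmonic maps of bounded energy from a closed surface to a closed real-analytic manifold form finitely many path components and have finitely many energies. We also prove a gradient inequality for all maps of bounded energy, with no restriction on bubbling. It follows that the body map of the harmonic map flow is continuous at every finite-time singularity, and that the flow has a unique weak limit at infinite time. The main step is to show that, near any bubble tree, the energy reduces to a function definable in an o-minimal structure.

## 1. Introduction

Let $\Sigma$ be a closed oriented surface with a fixed smooth metric, and let $\mathcal N$ be a closed real-analytic Riemannian manifold. Write $E(u)=\frac12\int|du|^2$ and let $\tau(u)$ be the tension field.

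Chen and Li [CL] proved that harmonic maps of bounded energy from stratified spheres lie in finitely many homotopy classes. They used this to force finite-time singularities of the harmonic map flow $\partial_tu=\tau(u)$. Two well-known conjectures ask for much finer control of such bubble trees and singularities.

* **Simon and Lin** (see [Lin, R2]): the set of energies of harmonic maps $S^2\to\mathcal N$ is discrete.
* **Topping** [T3]: at a finite singular time $T$ of the flow, the body map $u(T)=\lim_{t\uparrow T}u(t)$ is continuous.

Both statements fail for some smooth targets.

**Previous results.** Simon's Łojasiewicz inequality [Si] excludes accumulation of energies in the absence of bubbling. For general analytic targets, the first level it does not cover is twice the least energy of a nonconstant harmonic sphere. Rupflin [R2] excluded accumulation at that level for 3-manifolds, under nondegeneracy and transversality assumptions.

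Gradient inequalities in the presence of bubbling were known for maps between round spheres (Topping [T1, T2], Waldron [W1]), for certain Kähler targets, and for certain trees with one bubble (Rupflin [R1, R2]).

Topping's conjecture was known in special settings, such as almost holomorphic flows [SW]. For general analytic targets, Rupflin, Waldron and Woodward [RWW] recently proved it at points where only one bubble forms, using a criterion of Waldron [W2].

**New results.** We prove both conjectures in full.

**Theorem 1.** For every $\Lambda$, the space of harmonic maps $\Sigma\to\mathcal N$ with $E\le\Lambda$ has finitely many path components in the $C^\infty$ topology, and $E$ takes finitely many values on it.

Call $\varphi:[0,\infty)\to[0,\infty)$ *admissible* if it is nondecreasing, vanishes exactly at $0$, and satisfies $\int_0^1dh/\varphi(h)<\infty$.

**Theorem 2.** For every $\Lambda$ there are a finite set $\Xi\subset\mathbb R$ and an admissible $\varphi$ such that every smooth $u:\Sigma\to\mathcal N$ with $E(u)\le\Lambda$ satisfies
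$$\|\tau(u)\|_{L^2}\ge\varphi\big(\operatorname{dist}(E(u),\Xi)\big).$$

**Theorem 3.** Let $u$ be a smooth harmonic map flow on $\Sigma\times[0,T)$ with $T<\infty$, and let $x_0\in\Sigma$. Then $u(x,t)$ has a limit $y_0$ as $(x,t)\to(x_0,T)$ in the region $\operatorname{dist}(x,x_0)\ge3\sqrt{T-t}$. In particular, $u(T)$ extends continuously to $\Sigma$.

No neck forms. More precisely, if $t_n\uparrow T$ and $(T-t_n)\|\partial_tu(t_n)\|_{L^2}^2\to0$, then the maps $u(x_0+\sqrt{T-t_n}\,\cdot\,,t_n)$ subconverge on $B_4$, without necks, to a bubble tree whose body is the constant $y_0$.

**Theorem 4.** A smooth harmonic map flow on $\Sigma\times[0,\infty)$ satisfies $\int_0^\infty\|\partial_tu\|_{L^2}\,dt<\infty$. As $t\to\infty$, its energy measures converge, and $u(t)$ converges to a harmonic map in $L^2$ and smoothly away from a finite set.

Theorem 4 applies to Struwe's solution [St] after its last singular time. We do not claim that $\varphi$ is a power, or that the bubbles themselves are unique.

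**Method.** A harmonic neck depends on its length $L$ through a possibly divergent series in $L$ and $e^{-L}$. In §2 we show that functions with such expansions, in any number of lengths, are o-minimal, provided the expansions obey Gevrey-type bounds. In §3 we prove these bounds for necks. In §4 we carry out Simon's finite-dimensional reduction near a bubble tree and apply Kurdyka's inequality. The theorems follow in §§5–6.

Section 2 draws on Ilyashenko's quasianalyticity argument for Dulac maps [I], on Watson's lemma, and on the use of valuations and Hardy fields in [DMM]. For expansions without polynomial factors in $L$, an o-minimality theorem is due to Kaiser, Rolin and Speissegger [KRS].

## 2. Dulac functions are o-minimal

**Definition 2.1.** A map $\Phi$ from $(L_0,\infty)$ to a real Banach space is a *Dulac curve* if there are $c,C>0$ and vector-valued polynomials $P_\mu$, with $P_0=:\Phi(\infty)$ constant, such that the following holds. The map $\Phi$ extends holomorphically to the sector $\operatorname{Re}L>L_0$, $|\operatorname{Im}L|<c\operatorname{Re}L$, and there
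$$\|P_\mu(L)\|\le(\mu+|L|)^{C\mu},\qquad\Big\|\Phi(L)-\sum_{\mu<N}P_\mu(L)e^{-\mu L}\Big\|\le Ce^{-cN\operatorname{Re}L}\tag{2.1}$$
for $\mu\ge1$ and $1\le N\le e^{c\operatorname{Re}L}$.

A *Dulac function* is a function of finitely many real variables of the form
$$f(x,L)=G\big(x,\Phi_1(L_1),\dots,\Phi_m(L_m)\big),$$
where the $\Phi_i$ are Dulac curves and $G$ is real analytic near $(x_\infty,\Phi_1(\infty),\dots,\Phi_m(\infty))$. We consider it on a small box $|x_j-x_{\infty,j}|\le r$, $L_i\ge1/r$.

By Cauchy's estimates, Dulac functions form an algebra closed under partial derivatives.

**Proposition 2.2.** Let $f_1,\dots,f_k$ be Dulac functions and let $p_n\to(x_\infty,\infty)$. Then every box contains a path-connected set which contains $p_n$ for infinitely many $n$ and on which each $f_i$ has constant sign ($+$, $-$ or $0$).

**Theorem 2.3.** Any finitely many Dulac functions are definable in one o-minimal expansion of the real field.

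*Proof of Theorem 2.3 from Proposition 2.2.* We use Lion's theorem [Lio]. Consider algebras of smooth functions on the spaces $\mathbb R^d$ which contain the affine functions and are closed under partial derivatives, affine substitutions, and inversion of nowhere vanishing functions. If every square system of equations from these algebras has finitely many nondegenerate solutions, then all the functions are definable in one o-minimal structure.

Apply this to the algebras generated by our functions after the substitutions $x_j=x_{\infty,j}+2ry_j/(1+y_j^2)$ and $L_i=1/r+\tilde y_i^2$. Suppose that some system has infinitely many nondegenerate solutions.

Introduce a new variable for each argument of each Dulac function occurring in the system, tied to the old variables by a polynomial equation. Take a sequence of distinct solutions along which every variable converges in $[-\infty,\infty]$. Regard the bounded $L$-variables as $x$-variables, replace the unbounded old variables by their reciprocals, and clear denominators. Since $e^{-L}$ and $Le^{-L}$ are Dulac curves, multiplication by powers of $e^{-L}$ turns all the equations into Dulac equations.

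Apply Proposition 2.2 to these equations and to the reciprocals. It gives a connected set of solutions containing infinitely many of the isolated ones. This is impossible. ∎

The rest of this section proves Proposition 2.2.

### 2.1. Chart fields

Fix a nonprincipal ultrafilter on $\mathbb N$, and let ${}^*\mathbb R$ be the corresponding ultrapower of $\mathbb R$. "Almost all $n$" refers to this ultrafilter. In ${}^*\mathbb R$, the symbols $O$, $o$ and $\asymp$ refer to real constants.

A *chart* is a filter $\mathcal F$ on some $\mathbb R^d$ with a basis of connected open sets, together with a sequence $y_n$ which lies in each member of $\mathcal F$ for almost all $n$. A statement holds *along $\mathcal F$* if it holds on some member. A *chart field* is a field $K\supset\mathbb R$ of germs along $\mathcal F$ of real-analytic functions.

The map $a\mapsto a^*=(a(y_n))$ embeds $K$ in ${}^*\mathbb R$, with image $K^*$. By connectedness, $a$ has the sign of $a^*$ along $\mathcal F$.

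Let $T$ be a positive infinite element of ${}^*\mathbb R$, or the symbol $\infty$. A chart field is *$T$-good* if it is real closed and has the following two properties.

**(L)** For each nonzero $a\in K$ and each real $\epsilon>0$ there is $b\in K$ with $|\log|a||\le b$ along $\mathcal F$ and $b^*\le\epsilon T$.

**(W)** There is $M\in K$, called the *clock*, with $M^*$ positive infinite and with the following property. Let $S\subset K\setminus\{0\}$ be finite, let $U\in\mathcal F$ be a sufficiently small connected open set, and let $h\not\equiv0$ be analytic on $U$. Then there are a number $A$ and an analytic curve $\gamma:[s_0,\infty)\to U$ such that $h\circ\gamma\not\equiv0$ and $M(\gamma(s))\ge e^s$, and each $a\circ\gamma$, $a\in S$, extends holomorphically and without zeros to the discs
$$|z-s|<(\log M(\gamma(s)))^{-A}.$$

We call $\gamma$ a *test curve* and write $a(s)$ for $a(\gamma(s))$. By the Landau–Schottky theorem, a holomorphic function on the unit disc omitting $0$ and $1$ satisfies $|a'|\le C|a|(1+|\log|a||)$ on the half disc. So, after adding the nonzero elements $a-1$ to $S$ and increasing $A$ by $2$, we have
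$$\big|\log\big(a(z)/a(s)\big)\big|\le C\,\frac{1+|\log|a(s)||}{(\log M(s))^2}.\tag{2.2}$$

We say that an estimate holds *on test discs* if, for suitable $U$ and $S$, it holds on these smaller discs for all large $s$. Two consequences of (2.2) will be used repeatedly:

* If $\log|a|=O(\log M)$ along $\mathcal F$, then $a(z)/a(s)\to1$ on test discs.
* If $0<\rho\to0$ and $|a|\le\rho^\lambda$ along $\mathcal F$, then $|a|\le|\rho|^{\lambda-o(1)}$ on test discs.

*Real closure.* The analytic germs algebraic over a chart field $K$ form a domain, hence a field. This field is a real closure of $K$, because the real roots of a polynomial with nonvanishing discriminant are analytic over a connected set. It inherits (L), since its nonzero elements are bounded above and below by elements of $K$. It inherits (W): put the nonzero coefficients and the discriminants of the relevant minimal polynomials into $S$.

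**Lemma 2.4.** Let $K$ be $T$-good and $\xi\in{}^*\mathbb R$. Suppose $\log|a|=o(T)$ for all nonzero $a\in K^*(\xi)$. Then there is a $T$-good $K'\supset K$, on a chart projecting to that of $K$ and with the same clock, such that $\xi\in K'^*$ and:

(a) Every element of $K'^*$ is bounded by an element of $K^*(\xi)$.

(b) Let finitely many elements of $K'$ be given, together with a small connected open $U'\in\mathcal F'$ and an analytic $h\not\equiv0$ on $U'$. Then some analytic section $U\to U'$, with $U\in\mathcal F$, pulls these elements back into $K$ and pulls $h$ back to a nonzero germ.

(c) If $\xi>K^*$, then $K'^*$ is the real closure of $k^*(\xi)$ for a real closed $k\supset K$ with $\xi>k^*$.

*Proof.* Assume $\xi\notin K^*$. Add a coordinate $x$ with $x^*=\xi$, and use the filter generated by the sets
$$\{(y,x):y\in U,\ a(y)<x<b(y)\},\qquad a,b\in K\cup\{\pm\infty\},\quad a^*<\xi<b^*.$$
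Polynomials over $K$ split into linear factors and positive quadratic factors. Hence $K(x)$ is a chart field. Let $K'$ be its real closure.

For (b), use the sections $x=\lambda a+(1-\lambda)b$ with real $\lambda\in(0,1)$, replacing an infinite endpoint by $a+1$ or $b-1$. They sweep out an open set, so $h$ does not vanish on all of them. The pullbacks are analytic germs algebraic over $K$, so they lie in $K$. Property (W) follows from (b).

It remains to arrange (L). It is trivial if $T=\infty$, and it is inherited if $K^*(\xi)$ is bounded by $K^*$. Otherwise we may replace $\xi$ by $\pm\xi$ or $\pm1/(\xi-a^*)$ and assume $\xi>K^*$. Every nonzero element of $K'$ then lies in absolute value between two powers of $x$. If $\xi\le T^C$ for an integer $C$, then $b=x^{1/(2C)}$ proves (L).

Finally, suppose $\xi$ exceeds all powers of $T$. We may assume that $K$ contains $b_0>0$ with $b_0^*\asymp T$. Indeed, if it does not, then $|T-a^*|\asymp\max(T,|a^*|)$ for all $a\in K$, so we can first adjoin $T$ by one of the cases already treated. Now use instead the filter generated by
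$$a(y)<x<e^{\epsilon b_0(y)},\qquad a\in K,\ \epsilon>0.$$
By (L) for $K$, these intervals contain $(a,a+1)$ along $\mathcal F$. They contain $\xi$ because $\log\xi=o(T)$. The arguments above apply unchanged, and (L) holds by construction. ∎

*Lifting.* For positive infinite $\sigma$, let $\mathcal O$ be one of the valuation rings
$$\{\xi:\log^+|\xi|=o(\sigma)\}\ \text{ with }\sigma=O(T),\qquad\{\xi:\log^+|\xi|=O(\sigma)\}\ \text{ with }\sigma=o(T).$$
Suppose $K^*\subset\mathcal O$ and $\xi\in\mathcal O$. Either $\xi$ is congruent to an element of $K^*$ modulo the maximal ideal, or every $\xi-a^*$ is a unit and $K^*(\xi)\subset\mathcal O$. So Lemma 2.4 extends $K$, within $\mathcal O$, to contain an element congruent to $\xi$. We call this *lifting* $\xi$.

**Lemma 2.5.** Let $k$ be $T$-good, with $T\neq\infty$ and clock $M^*=o(T)$. Let $\ell_1,\dots,\ell_r\in k$ be positive, and suppose every nontrivial rational combination of the $\ell_j^*$ is $\asymp T$. Put $t_j=e^{-\ell_j}$. Then $k(t)$ is a chart field on the same chart. Its real closure is $T'$-good, with clock $\ell_1$, whenever $T=o(T')$.

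*Proof.* By (L), $\log|a|=o(\ell_1)$ along $\mathcal F$ for nonzero $a\in k$. The ratios $\ell_j/\ell_1$ tend to rationally independent real numbers. So a nonzero polynomial in $t$ has the form
$$a\,t^\alpha\Big(1+\sum a_\beta t^\beta\Big),\qquad\beta\cdot\ell\ge c\ell_1,$$
and the sum tends to $0$. Thus $k(t)$ is a chart field, and multiples of $\ell_1$ prove (L).

Since $\ell_1\ge M$, we may use $\ell_1$ as the clock of $k$. By (2.2), $\ell_j(z)/\ell_j(s)\to1$ on test discs and the sum stays small there. This proves (W). ∎

### 2.2. Induction on scales

Let $p^*=(p_n)$. Choose a $\mathbb Q$-basis of the span of the $L_i^*$, adapted to the filtration by order of magnitude, and use it as coordinates in place of $L$. We may then assume the following.

* Each coordinate of $p^*$ is finite or positive infinite. We write $x$ for the finite coordinates and $x_\infty$ for their standard parts.
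* A nontrivial rational combination of infinite coordinates of one order of magnitude has that same order.
* Each $L_i$ is a rational linear form in coordinates of size $O(L_i^*)$.

Add the infinite coordinates to the list of the $L_i$.

Let $\sigma$ be positive infinite. A coordinate or an $L_i$ is *active* if its value at $p^*$ is $O(\sigma)$. Let $\mathcal A_\sigma$ be the algebra of Dulac functions of $x$ and the active $L_i$. Let $T_\sigma$ be the least inactive $L_i^*$, or $\infty$ if there is none. A number is *$\sigma$-flat* if it is $O(e^{-N\sigma})$ for every $N\in\mathbb N$.

A *stage at $\sigma$* is a $T_\sigma$-good field $K$ with a tuple $q$ of its elements, indexed by the active coordinates, such that:

* **(S1)** $\log|a^*|=O(\sigma)$ for nonzero $a\in K$; the clock satisfies $M^*=o(T_\sigma)$; and the active $L_i^*$ are $O(M^*)$.
* **(S2)** Each $q_j^*-p_j^*$ is $\sigma$-flat.
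* **(S3)** $f\circ q\in K$ for all $f\in\mathcal A_\sigma$.

A coordinate is *exact* if $q_j^*=p_j^*$.

It suffices to find a stage at which all coordinates are active and exact. Then each $f_i\circ q$ has constant sign on a small connected $U\in\mathcal F$, and $q(y_n)=p_n$ for almost all $n$. So $q(U)$ is the set required in Proposition 2.2.

For the first stage, choose an infinite $\omega$ with $\omega^2\le L_i^*$ for all $i$ and $|x^*-x_\infty|\le e^{-\omega}$. Take the real algebraic germs at $y=+\infty$, with $y^*=\omega$, $M=y$, $\gamma(s)=e^s$, $\sigma=\log\omega$ and $q=x_\infty$.

Given a stage which is not final, put $T=T_\sigma$ and $\delta=\max_j|q_j^*-p_j^*|$.

**Case I: $T\ne\infty$ and $\delta\le e^{-cT}$ for some real $c>0$.** Lift the coordinates of order $T$, using the first valuation ring at scale $T$. This gives a $T$-good $k\supset K$ and elements $\ell_j\in k$ within $e^{-c'T}$ of these coordinates. Put $t_j=e^{-\ell_j}$, let $K_0$ be the real closure of $k(t)$, and let $q^0=(q,\ell)$.

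**Case II: $\delta>0$ and $\log(1/\delta)=o(T)$.** Adjoin $1/\delta$ by Lemma 2.4. The result $K_0$ is the real closure of $k(t_1)$, where $t_1^*=\delta$ is smaller than every positive element of $k^*$. Obtain $q^0$ from $q$ by adding $\pm t_1$ to one coordinate, so that this coordinate becomes exact.

In both cases put $\rho=t_1$ and $\sigma'=\log(1/\rho^*)$. The field $K_0$ is $T_{\sigma'}$-good.

We shall construct a stage at $\sigma'$ which keeps the exact coordinates of $q^0$. Case I activates a new coordinate and Case II makes a new coordinate exact, so the process terminates.

Let $w\in\mathbb R^e$ denote displacement from $q^0$ in its non-exact coordinates. The displacement $w^*$ of $p^*$ satisfies $|w^*|\le(\rho^*)^{2\kappa}$ for some rational $\kappa\in(0,1)$. Lift $w^*$, using the second valuation ring at scale $\sigma'$. This gives $K_1\supset K_0$ and $W\in K_1^e$ such that $W^*-w^*$ is $\sigma'$-flat.

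The formula
$$v(a)=\lim_{\mathcal F}\frac{\log|a|}{\log\rho}$$
defines a real valuation on $K_1$. It is trivial on $k$, and the $v(t_j)$ are rationally independent. Let $R$ be the ring of finite sums $\sum c_\alpha t^\alpha$ with $c_\alpha\in k$ and rational exponents. Its completion is a complete valued field with real closed residue field and divisible value group, so it is real closed. Hence $R$ is dense in $K_0$. Write $\hat K_0\subset\hat K_1$ for the completions.

Let $\mathcal B$ be the $R[w]$-algebra generated by the functions $f(q^0+w)$, $f\in\mathcal A_{\sigma'}$. It is closed under $\partial_w$. Along the filter, each of its elements is holomorphic in $w$ on a fixed complex ball.

For a newly active $L_i$ we have $e^{-L_i(q^0)}=c_it^{\alpha_i}$, with $c_i\in k$ and $v(t^{\alpha_i})>0$. Insert the expansions (2.1) of the newly active curves and apply Taylor's formula at $q$. Each $f\in\mathcal B$ then has an expansion
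$$\hat f=\sum c_{\alpha\beta}\,t^\alpha w^\beta,\qquad c_{\alpha\beta}\in k.$$
The coefficients lie in $k$ by (S3). They are polynomials in finitely many elements of $k$ and in derivatives of finitely many functions $G$ and $\Phi_i$, evaluated at $q$. In particular, *they are all analytic on one member of the filter*.

The map $f\mapsto\hat f$ is a homomorphism, commuting with $\partial_w$, into the Tate algebra $\mathcal T=\hat K_0\langle w/\rho^\kappa\rangle$. For every $N$, a large enough finite part $f^{[N]}$ of $\hat f$ satisfies
$$|f-f^{[N]}|\le|\rho|^N\qquad\text{for }|w|\le|\rho|^\kappa\tag{2.3}$$
along the filter. This also holds on test discs. Indeed, by (2.2) and (S1), there the finite coordinates stay near $x_\infty$ and the active $L_i$ stay well inside their sectors.

Call $f$ *normalized* if all monomials from $R$ used in writing it have positive valuation. This is achieved by multiplying by a power of $\rho$, and it implies $|f|\le1$.

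Let $\mathfrak P\subset\mathcal T$ be the prime ideal of series vanishing at $W\in\hat K_1^e$, and let $\mathfrak p=\{f\in\mathcal B:\hat f\in\mathfrak P\}$. By (2.3):

* if $f\in\mathfrak p$, then $f(W)=O(\rho^N)$ for all $N$;
* if $f\notin\mathfrak p$, then $f(W)$ is asymptotic to a nonzero element of $K_1$.

Choose normalized $g=(g_1,\dots,g_b)$ in $\mathfrak p$ and a splitting $w=(w',w'')$ such that
$$J=\det(\partial g/\partial w'')\notin\mathfrak p,$$
with $b$ maximal. We allow $b=0$ and $J=1$. Fix an integer $B>v(\hat J(W))+1$.

The contraction principle and the bound $|g|\le1$ give the following. If $w$ and $\varrho>0$ are small and
$$|J(w)|>\varrho^B,\qquad|g(w)|<\varrho^{4B},\tag{2.4}$$
then $g$ has a unique zero $Z(w)$ within $\varrho^{2B}$ of $w$ having the same $w'$-coordinates. It depends analytically on parameters, and $|Z(w)-w|\le C\varrho^{-B}|g(w)|$. This applies at $w=W$ with $\varrho=|\rho|$, both along the filter and on test discs.

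**Lemma 2.6.** If $f\in\mathfrak p$, then $f(Z(W))$ is the zero germ.

Granting the lemma, every germ $f(Z(W))$ with $f\in\mathcal B$ is either zero or asymptotic to a nonzero element of $K_1$, with relative error $O(\rho)$. The same estimate holds on test discs. So these germs generate a chart field satisfying (W).

Its real closure $K'$ contains $K_0$, and its nonzero elements lie between powers of $\rho$. Hence $K'$ satisfies (L) and (S1). With $q'=q^0+Z(W)$ it also satisfies (S2) and (S3). This is the next stage.

### 2.3. Proof of Lemma 2.6

We may assume that $f$ is normalized.

**Step 1: a formal identity.** The $e-b$ derivations
$$D_i\phi=\det\frac{\partial(g,\phi)}{\partial(w'',w'_i)}$$
preserve $\mathfrak p$, by maximality of $b$. Hence they preserve the ideal of $\mathcal T$ generated by $\hat{\mathfrak p}$. In characteristic zero they also preserve every minimal prime $Q$ over that ideal. Choose such a $Q\subset\mathfrak P$.

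The $D_i$ are independent modulo $Q$, since $\hat J\notin Q$. So the gradients of the elements of $Q$ have rank at most $b$ modulo $Q$.

The ring $\mathcal T$ is regular and Noetherian [BGR]. In characteristic zero the rank just mentioned equals the height of $Q$. This is the Jacobian criterion; it holds because $\mathcal T/Q$ is finite and generically étale over a Tate algebra. Thus $Q$ has height at most $b$.

On the other hand, $\hat J\notin\mathfrak P$ shows that $\hat g$ is part of a regular system of parameters of $\mathcal T_{\mathfrak P}$. So it generates a prime of height $b$ there, which must be $Q\mathcal T_{\mathfrak P}$. Therefore
$$\eta\hat f\in(\hat g)\quad\text{for some }\eta\in\mathcal T\setminus\mathfrak P.$$
Scale $\eta$ to have Gauss norm at most one, and fix $B_1>v(\eta(W))$.

**Step 2: specialization.** Suppose $f(Z(W))$ is not zero. The conditions
$$v(w)>\kappa,\quad v(\hat J(w))<B-1,\quad v(\eta(w))<B_1,\quad v(\hat g(w))>5B+B_1$$
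hold at $W$. By truncation, they follow from finitely many strict polynomial inequalities over $K_0$ which hold at $W$. Repeated use of Lemma 2.4(b) gives $w_1\in K_0^e$ which satisfies them and for which $f(Z(w_1))$ is not zero.

We can replace $w_1$ by some $w_0\in R^e$. To see this, take $N$ large and $w_2\in R^e$ with $v(w_2-w_1)>N$. The graphs of $w_2+\lambda\rho^N$, for $\lambda\in(-1,1)^e$, fill an open set containing the graph of $w_1$. So $f\circ Z$ is nonzero on one of them.

Put $h=f(Z(w_0))$. This is a nonzero analytic germ on the chart of $K_0$. By Hensel's lemma, $\hat g$ has a zero $\hat Z\in\hat K_0^e$ with the same $w'$-coordinates as $w_0$ and with $v(\hat Z-w_0)>4B+B_1$. Then $\eta(\hat Z)\ne0$, so
$$\hat f(\hat Z)=0.$$

**Step 3: $h$ is doubly exponentially small.** Let $c_0t^{\alpha_0}$ be the leading term of $\hat J(w_0)$. Hensel's iteration gives the coefficients of $\hat Z$ as polynomials in $c_0^{-1}$ and the coefficients of $w_0$ and $\hat g$. These, and the coefficients of $\hat f$, are all analytic on one connected $U\in\mathcal F$. So the identities $\hat g(\hat Z)=\hat f(\hat Z)=0$ hold coefficient by coefficient *at every point* $y\in U$.

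Consider the exponents of $t$ in the coefficients from $R$ used to write $f$ and $g$, and in
$$\rho,\quad\rho^\kappa,\quad t^{\alpha_i},\quad\rho^{-\kappa}w_0,\quad t^{-\alpha_0}\hat J(w_0),\quad\rho^{B-1}t^{-\alpha_0},\quad\rho^{-5B}\hat g(w_0).$$
By Dickson's lemma, they lie in a monoid generated by finitely many $\alpha$ with $v(t^\alpha)>0$. Choose an integer vector $\nu$, close in direction to $(v(t_j))_j$, such that $\alpha\cdot\nu$ is a positive integer for each generator. At a fixed $y$, the substitution
$$t^\alpha\mapsto\zeta^{\alpha\cdot\nu}t^\alpha$$
turns our formal identities into identities of power series in a complex variable $\zeta$.

Define functions $f_N(\zeta,w)$ and $g_N(\zeta,w)$ as follows. Make the substitution in the coefficients from $R$ and, in Case II, in $q^0$. In Case I, replace each newly active $\Phi_i(L_i)$ by
$$\sum_{\mu<N}P_{i,\mu}(L_i)\big(\zeta^{\alpha_i\cdot\nu}e^{-L_i}\big)^\mu.$$

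Let $|\zeta|\le2$, put $\varrho=\rho|\zeta|^{\nu_1}$, and let $N_1\le N\le\rho^{-\epsilon}$, with $N_1$ large and $\epsilon$ small. By (2.1), the $\mu$-th term of this sum has norm at most $\varrho^{c\mu}$ for $\mu\ge1$. So Taylor's formula applies with remainders of any fixed order in $\varrho$, uniformly in $N$.

It follows that, on a member of $\mathcal F$ independent of $N$, the functions $f_N$ and $g_N$ are holomorphic and bounded by $1$, and $g_N(\zeta,\cdot)$ satisfies (2.4) at $w_0(\zeta)$ for $0<|\zeta|\le2$. Let $Z_N(\zeta)$ be the resulting zero. Then
$$H_N(\zeta)=f_N(\zeta,Z_N(\zeta))$$
is bounded by $1$, and both $Z_N$ and $H_N$ extend holomorphically over $\zeta=0$.

The functions $f_N$ and $g_N$ agree with the substituted formal series modulo $\zeta^N$. The Jacobian vanishes to order at most $B\nu_1$. Hence $Z_N$ agrees with the substituted $\hat Z$ modulo $\zeta^{N-B\nu_1}$, and $H_N$ vanishes to that order. By Schwarz's lemma,
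$$|H_N(1)|\le2^{B\nu_1-N}.$$

In Case II nothing depends on $N$, so $N$ is unrestricted, and $H_N(1)=h$. Thus $h=0$, a contradiction.

In Case I, (2.1) gives $|h-H_N(1)|\le C\rho^{cN-B}$. The clock is $M=\log(1/\rho)$. Taking $N=\lfloor\rho^{-\epsilon}\rfloor$, we get
$$|h|\le\exp(-c\,e^{\epsilon M})\quad\text{along }\mathcal F.\tag{2.5}$$

**Step 4: $h$ vanishes.** By (W), choose a test curve on which (2.5) holds and $h\not\equiv0$. By (2.3) and (2.4), we may arrange that $h$ extends to the test discs with $|h|\le1$.

Fix a large $s_1$. There are arbitrarily large $s$ such that $M(s)=\max_{[s_1,s]}M$. For such $s$, the discs of radius $(\log M(s))^{-A}$ centred on $[s_1,s]$ all lie in test discs.

On the real diameter of the last disc we have $M\ge M(s)/2$, by (2.2). So (2.5) and the two-constants theorem give $\log|h|\le-ce^{\epsilon M(s)/2}$ on the concentric half disc.

Propagate this bound back to $s_1$ by the three-circles theorem. Each step multiplies the bound by a fixed factor in $(0,1)$. Since $s\le\log M(s)$, the number of steps is $O((\log M(s))^{A+1})=o(M(s))$. Thus
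$$\log|h(s_1)|\le-c\,e^{\epsilon M(s)/2-o(M(s))}\longrightarrow-\infty.$$
So $h$ vanishes on the test curve, a contradiction.

This proves Lemma 2.6, and with it Proposition 2.2 and Theorem 2.3. ∎

## 3. Harmonic necks are Dulac curves

Let $A(u)$ be a symmetric bilinear map on $\mathbb R^d$ depending analytically on $u$ near $0$. On $C_\ell=[-\ell,\ell]\times S^1$ consider
$$\mathcal Pu=\Delta u-A(u)(u_s,u_s)-A(u)(u_\theta,u_\theta).$$
In analytic coordinates on $\mathcal N$, the tension field has this form.

Write $u=\bar u(s)+u^\perp$, where $\bar u$ is the mean over $S^1$. Let $Z_s$ be the part of $C_\ell$ within distance $1$ of $\{s\}\times S^1$. Put
$$\|f\|_{\mathcal Y}=\sup_se^{(\ell-|s|)/8}\|f\|_{L^2(Z_s)},\qquad\|u\|_{\mathcal X}=\|u\|_\infty+\|\nabla u\|_{\mathcal Y}+\|\nabla^2u\|_{\mathcal Y},$$
$$\mathcal Du=\big(\bar u(0),\ e^{\ell/8}\bar u'(0),\ u^\perp(-\ell),\ u^\perp(\ell)\big),$$
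where the last two entries are measured in $H^{3/2}$.

Fourier series give
$$\|u^\perp\|_{H^2(Z_s)}\le Ce^{|s|-\ell}\|u^\perp(\pm\ell)\|_{H^{3/2}}+C\int e^{-|s-s'|}\|\Delta u\|_{L^2(Z_{s'})}\,ds'.\tag{3.1}$$
The mean is recovered by integrating twice from $s=0$. Hence $(\Delta,\mathcal D)$ is an isomorphism from $\mathcal X$ onto $\mathcal Y\times\{\text{data}\}$, with bounds independent of $\ell\ge4$.

The nonlinearity is analytic and quadratic from $\mathcal X$ to $\mathcal Y$, uniformly in $\ell$. So small complex data determine a unique small solution of $\mathcal Pu=0$, which depends holomorphically on the data. For all small $u$ and $\tilde u$,
$$\|u-\tilde u\|_{\mathcal X}\le C\big(\|\mathcal Du-\mathcal D\tilde u\|+\|\mathcal Pu-\mathcal P\tilde u\|_{\mathcal Y}\big).\tag{3.2}$$

Let $\mathcal W$ be the space of mean-zero functions on $S^1$ with $\sum(1+|n|)^2|\hat\xi_n|<\infty$. For small $\mathbf d=(p,b,\xi_-,\xi_+)\in\mathbb R^{2d}\times\mathcal W^2$, let $h_\ell[\mathbf d]$ be the small solution with
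$$\bar h(0)=p,\qquad\bar h'(0)=e^{-\ell/4}b,\qquad h^\perp(\pm\ell)=\xi_\pm.$$
Identify the two *end collars* $0\le\ell-|s|\le2$ with fixed cylinders.

**Proposition 3.1.** The map
$$L\mapsto\big(\mathbf d\mapsto h_{4L}[\mathbf d]|_{\text{end collars}}\big)$$
is a Dulac curve. It takes values in the space of bounded holomorphic maps from a fixed ball of complex data to $H^2$ which are real on real data.

*Proof.* **Formal solution.** Put $\varepsilon=e^{-\ell/4}$ and
$$e_{jk}=e^{-(|j|+|k|)\ell}\,e^{j(s+i\theta)+k(s-i\theta)},\qquad j,k\in\mathbb Z.$$
Then $e_{jk}e_{j'k'}=\varepsilon^{4a}e_{j+j',k+k'}$, where
$$a=|j|+|j'|-|j+j'|+|k|+|k'|-|k+k'|\ge0.$$

Now treat $\varepsilon$, $\ell$ and $s$ as independent symbols, keeping this multiplication rule. For $R\ge\max(N,2)$, let $\mathcal S_N$ be the space of series, modulo $\varepsilon^N$, in the monomials
$$\varepsilon^\mu\ell^\beta s^\alpha e_{jk},\qquad\alpha+\beta\le\mu.$$
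Give it the $\ell^1$ norm in which this monomial has weight $R^{\alpha+\beta-2\mu}(1+|j|+|k|)^2$. It is a Banach algebra.

The operators $\partial=\frac12(\partial_s-i\partial_\theta)$ and $\bar\partial$ act on the polynomial coefficient of $e_{jk}$ as $j+\frac12\partial_s$ and $k+\frac12\partial_s$. For $j\ne0$, invert the first by a Neumann series. The inverse has norm at most $2/|j|$, because all degrees are at most $R$. For $j=0$, use $2\int_0^s$. Treat $k$ in the same way, and perform the integrations first. This defines a right inverse $\mathcal G$ of $\partial\bar\partial$.

We claim that
$$(m_0,m_1,m_2)\mapsto\mathcal G(m_0\,\partial m_1\,\bar\partial m_2)\tag{3.3}$$
is a bounded trilinear map on $\mathcal S_N$, uniformly in $N$ and $R$.

It suffices to consider monomials. Let $j=j_0+j_1+j_2$ and $a=|j_0|+|j_1|+|j_2|-|j|$. The first indices contribute the factor $\varepsilon^{4a}$, of weight $R^{-8a}$, and $|j_1|\le|j|+a$.

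* If $j\ne0$, the derivative $\partial$ and its inverse together cost at most $2(|j_1|+1)R^{-8a}/|j|\le C$.
* If $j=0$, the term $j_1m_1$ of $\partial m_1$ costs at most $2aR^{1-8a}\le C$.
* If $j=0$, the term in which $s^{\alpha_1}$ is differentiated costs at most $(\alpha_1/2R)(2R/\alpha_1)=1$.

In each case the condition $\alpha+\beta\le\mu$ is preserved. The second indices are treated identically. This proves the claim.

Let $\mathcal HU$ be the formal harmonic function with the same data as $U$. For $n>0$, the harmonic function equal to $e^{in\theta}$ at $s=\ell$ and to $0$ at $s=-\ell$ is
$$\frac{e_{n0}-\varepsilon^{8n}e_{0,-n}}{1-\varepsilon^{16n}},$$
and the other cases are symmetric. The mean of $U$ involves only the $e_{jj}$, which equal $\varepsilon^{8|j|}$ at $s=0$. These formulas show that $\mathcal H$ is uniformly bounded on $\mathcal S_N$. They also show that the harmonic function $H[\mathbf d]=p+\varepsilon bs+\cdots$ with data $\mathbf d$ has norm at most $C\|\mathbf d\|$.

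By the bound on (3.3), Picard iteration solves
$$U_N=H[\mathbf d]+(1-\mathcal H)\,\mathcal G\big(A(U_N)(\partial U_N,\bar\partial U_N)\big)$$
in $\mathcal S_N$. The solution is holomorphic on a fixed ball of data, and $\|U_N\|\le C\|\mathbf d\|$. The iterates, and therefore the coefficients of $U_N$, do not depend on $R$ and are compatible as $N$ varies.

Substituting $s=\pm(\ell-s')$ with $0\le s'\le2$ gives a series $\sum_\mu P_\mu(\ell)\varepsilon^\mu$ with $\deg P_\mu\le\mu$. Taking $N=\mu+1$ and $R=\mu+|\ell|+3$ yields
$$\|P_\mu(\ell)\|\le C(\mu+|\ell|+3)^{2\mu}.$$
This is the first bound in (2.1).

**Complex lengths.** Fix a large real $\ell_0$. Let $\chi$ be an even cutoff on $[-\ell_0,\ell_0]$, equal to $0$ within distance $2$ of the ends and to $1$ beyond distance $3$. For complex $\ell$ with $|\ell-\ell_0|<c\ell_0$, pose the problem on the contour
$$s(\varsigma)=\varsigma+\lambda\int_0^\varsigma\chi,\qquad s(\ell_0)=\ell.$$
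Here $|\lambda|\le2c$. So $\partial_s^2+\partial_\theta^2$ is a small holomorphic perturbation of the Laplacian $\mathcal X\to\mathcal Y$ on $C_{\ell_0}$, and existence and (3.2) persist.

For real $\ell$ near $\ell_0$, uniqueness shows that we recover $h_\ell$. Hence the restrictions to the end collars patch together to a bounded holomorphic function on a sector.

**Comparison.** Take $R=e^{\ell_0/100}$ and $N\le R$. Then $\vartheta=|\varepsilon|R^2\le e^{-\ell_0/5}$. Evaluate the terms of $U_N$ with $\mu<N$ on the contour.

A monomial and its first two derivatives are bounded by $C\vartheta^\mu$ times its weight. There is an extra factor $e^{-(\ell_0-|\varsigma|)/2}$ if $(j,k)\ne(0,0)$. Nonconstant monomials with $j=k=0$ have $\mu\ge1$. Hence $\|U_N\|_{\mathcal X}\le C\|\mathbf d\|$.

The errors in the equation and in the data involve only monomials with $\mu\ge N$. So they are $O(e^{\ell_0/8}\vartheta^N)$ in the norms of (3.2). Therefore
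$$\|h_\ell-U_N\|_{\mathcal X}\le Ce^{\ell_0/8}\vartheta^N\le Ce^{-cN\ell_0}.$$
On the end collars, $U_N$ differs from $\sum_{\mu<N}P_\mu\varepsilon^\mu$ by $O(\vartheta^N)$. This gives the second bound in (2.1). ∎

## 4. The energy near a bubble tree

Embed $\mathcal N$ analytically and isometrically in a Euclidean space [N], and let $\Pi$ be the nearest-point projection. Let $u_n:\Sigma\to\mathcal N$ be smooth maps with bounded energy and
$$\tau_n:=\|\tau(u_n)\|_{L^2}\to0.$$

By [DT, QT, LW] (see also [P]), a subsequence *converges to a bubble tree* in the following sense.

There is a finite rooted tree. Each non-root vertex $v$, with parent $v^-$, has centres $c_n^v$ and scales $\lambda_n^v$ in a fixed isothermal chart. For the root we put $c=0$ and $\lambda=1$. These satisfy
$$\lambda_n^v/\lambda_n^{v^-}\to0,\qquad z_n^v=(c_n^v-c_n^{v^-})/\lambda_n^{v^-}\to z_\infty^v,$$
and siblings have distinct limit points.

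The rescaled maps $u_n(c_n^v+\lambda_n^v\,\cdot)$ converge in $H^2_{\rm loc}$, away from the points of the children of $v$, to a possibly constant harmonic map $\omega^v$. Its domain is $\Sigma$ for the root and $S^2$ otherwise. Finally, the energy and the oscillation of $u_n$ on each *neck*
$$\lambda_n^v/r\le|x-c_n^v|\le r\lambda_n^{v^-}$$
tend to $0$ as $n\to\infty$ and then $r\to0$.

**Remark 4.1.** If $a_n\ge0$ and $\sum a_n=\infty$, the subsequence can be chosen so that the sum over it still diverges.

Indeed, a sequence in a compact metric space has a convergent subsequence with this property. Choose nested index sets with divergent sums on which the diameter of the sequence tends to $0$, and take from them successive finite blocks with sum at least $1$.

The construction of the tree uses only finitely many extractions of this kind. They concern weak limits of rescaled maps and energy measures, relative scales and positions, and the largest energies of dyadic annuli in the necks for $r=1/j$, $j\in\mathbb N$. Once no further concentration occurs, the neck estimates hold without further extraction.

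**Proposition 4.2.** Suppose $u_n$ converges to a bubble tree, and let $E_*=\lim E(u_n)$.

(i) There is an admissible $\varphi$ such that $\tau_n\ge\varphi(|E(u_n)-E_*|)$ for all large $n$.

(ii) If the $u_n$ are harmonic, they lie in finitely many path components of the space of harmonic maps.

*Proof.* **Step 1: decay on the necks.** Identify a neck with $C_\ell$, $\ell=\ell_n^v$, by $|x-c_n^v|=r\lambda_n^{v^-}e^{s-\ell}$. In the cylindrical metric, the tension of $u_n$ is $O(\tau_ne^{s-\ell})$ in $L^2(Z_s)$. The Pohozaev identity on the enclosed disc gives
$$\Big|\int_{\{s\}\times S^1}|\partial_su_n|^2-|\partial_\theta u_n|^2\Big|\le C\tau_ne^{s-\ell}.\tag{4.1}$$

By $\epsilon$-regularity, $m(s)=\|\nabla u_n\|_{H^1(Z_s)}$ is at most $\eta$, where $\eta$ is as small as we wish for $r$ small and $n$ large. Also
$$\|\Delta u_n\|_{L^2(Z_s)}\le Cm(s)^2+C\tau_ne^{s-\ell}.$$
Estimate $u_n^\perp$ by (3.1), $\bar u_n'$ by (4.1), and $\bar u_n''$ by the equation. Then $m_*=\sup_se^{(\ell-|s|)/2}m(s)$ satisfies $m_*\le C(\eta+\tau_n^{1/2})+C\eta m_*$. Thus
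$$m(s)\le C(\eta+\tau_n^{1/2})\,e^{-(\ell-|s|)/2}.$$

On this neck use analytic coordinates on $\mathcal N$ centred at $\omega^v(\infty)$, and fix $r$ small. Then $u_n$ is small in $\mathcal X$, $\|\mathcal Pu_n\|_{\mathcal Y}\le C\tau_n$, and
$$p_n^v:=\bar u_n(0)\to0,\qquad b_n^v:=e^{\ell/4}\bar u_n'(0)\to0.$$

**Step 2: the model.** Let $S$ be the complement in $\Sigma$ of the middle parts $|s|<\ell-2$ of the necks. In the rescaled coordinates, $S$ depends only on $z=(z^v)$.

Identify $S$ with a fixed surface by diffeomorphisms which are affine in $z$ and are translations near the regions $-1\le\ell-|s|\le2$. The conformal structure of $S$ then depends analytically on $z$. Conversely, any $z$ near $z_\infty$ and any large $L^v=\ell^v/4$ determine centres and scales, and so a decomposition of $\Sigma$ into $S$ and necks.

Let $\omega$ be the limit map on $S$. Our Banach variable is
$$X=\big(\psi,\ z,\ (p^v,b^v)_v\big),\qquad\psi\in H^2(S,\omega^*T\mathcal N),$$
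near $X_\infty=(0,z_\infty,0)$. Put $u=\Pi(\omega+\psi)$.

At each end of each neck, let $\tilde u$ be the small harmonic map on $-1\le\ell-|s|\le1$ with the boundary values of $u$. Let $\xi$ be the value of $\tilde u^\perp$ on the circle $|s|=\ell$. By interior regularity, $\psi\mapsto\xi$ is analytic into every $C^k$. So it is analytic into $\mathcal W$, with compact derivative.

For $r$ small, the data $(p^v,b^v,\xi_-,\xi_+)$ lie well inside the ball of Proposition 3.1. Let $h$ be the corresponding harmonic map on each neck. Define
$$\mathcal R(X,L)=\Big(\operatorname{pr}_{T_\omega\mathcal N}\tau(u),\ \ (u-h)|_{\partial S},\ \ (\bar u-\bar h)|_{|s|=\ell}\Big).$$
The three components lie in $L^2$, in $H^{3/2}$ and in a finite-dimensional space.

Let $U(X,L):\Sigma\to\mathcal N$ equal $u$ outside the necks and $h$ on $|s|\le\ell-1$, with a fixed cutoff interpolation in between. Put $\mathcal E(X,L)=E(U(X,L))$.

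If $\mathcal R=0$, then $\tilde u=u$, and $u$ and $h$ agree on the boundary of each end collar. By uniqueness they agree on the collar. So $U$ is harmonic.

Both $\mathcal R$ and $\mathcal E$ are analytic functions of $X$ and of the Dulac curves $\Phi_v(L^v)$ of Proposition 3.1. For $\mathcal E$, add to the neck system one more component $h^0$, with zero data, whose Laplacian is the energy density $e(h)$. The enlarged system still has the form treated in §3. For a cutoff $\chi$ which vanishes near the ends and equals $1$ off the end collars, $\int\chi\,e(h)=\int h^0\Delta\chi$. This involves only the end collars.

The operator $D_X\mathcal R(X_\infty,\infty)$ is Fredholm. Indeed, up to compact and finite-dimensional terms, it is the Dirichlet problem for the Jacobi operator on $S$.

**Step 3: comparison with $u_n$.** Let $(X_n,L_n)$ be the parameters of $u_n$. By Step 1, $X_n\to X_\infty$.

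On the collars, $\tilde u_n-u_n=O(\tau_n)$ in $H^2$. By (3.2), $h-u_n=O(\tau_n)$ in $\mathcal X$. So $U_n=U(X_n,L_n)$ differs from $u_n$ by $O(\tau_n)$ in $H^2(S)$, and in $\mathcal X$ on each neck.

Put $t_v=e^{-cL^v}$, with $c>0$ small and rational. By (2.1), $\partial_{t_v}\Phi_v$ is bounded. We claim that at $(X_n,L_n)$,
$$\|\mathcal R\|+\|D_X\mathcal E\|+\sum_v|\partial_{t_v}\mathcal E|\le C\tau_n,\qquad|\mathcal E-E(u_n)|\le C\tau_n^2.\tag{4.2}$$

The bound on $\mathcal R$ is immediate. For the last bound, expand $E$ at $u_n$. The difference $U_n-u_n$ is $O(\tau_n)$ in $L^\infty\cap H^1(\Sigma)$. So both the first variation and the remainder are $O(\tau_n^2)$.

For the derivatives, note that $\tau(U_n)$ is supported in $S$ and is $O(\tau_n)$ in $L^2(S)$. This bounds the derivatives in $\psi$, $p$ and $b$.

Varying $z$ changes only the conformal structure of $S$. The resulting derivative of the energy changes by $O(\tau_n)$ if we replace $U_n$ by $u_n$. For $u_n$, it is the variation along a uniformly bounded vector field $Y$ on $\Sigma$. It therefore equals $\pm\int\tau(u_n)\cdot du_n(Y)=O(\tau_n)$.

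Varying $L^v$ has two effects. First, it changes $U$ on $S$ at rate $O(t_v)$, which contributes $O(t_v\tau_n)$. Second, it stretches the neck, which contributes a constant times
$$\int_{Z_0}|\partial_sU_n|^2-|\partial_\theta U_n|^2.$$
By the weights in $\mathcal X$, replacing $U_n$ by $u_n$ here costs $O(e^{-\ell/4}\tau_n)$. By (4.1), the integral for $u_n$ is $O(e^{-\ell}\tau_n)$. Hence $|\partial_{L^v}\mathcal E|\le Ct_v\tau_n$. This proves (4.2).

**Step 4: reduction.** Letting $n\to\infty$ gives $\mathcal R(X_\infty,\infty)=0$. Let $x$ be the projection of $X-X_\infty$ to the kernel of $D_X\mathcal R(X_\infty,\infty)$, and let $\pi$ be a projection onto its range.

The analytic implicit function theorem, with the values $\Phi_v$ as parameters, solves $\pi\mathcal R=0$ by $X=X(x,L)$. The function
$$F(x,L)=\mathcal E(X(x,L),L)$$
and the finitely many components of $(1-\pi)\mathcal R(X(x,L),L)$ are Dulac functions. By Theorem 2.3, they are definable in an o-minimal structure, together with $e^{-L}$.

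Let $x_n$ be the kernel coordinate of $X_n$. By (4.2), $\|X_n-X(x_n,L_n)\|\le C\tau_n$.

If the $u_n$ are harmonic, then $u_n=U(X(x_n,L_n),L_n)$, and $(x_n,L_n)$ lies in the definable set $\{\mathcal R(X(x,L),L)=0\}$. This set has finitely many path components, and $U$ maps it continuously into the space of harmonic maps. This proves (ii).

In general, $D_X\mathcal E$ and $\partial_t\mathcal E$ are uniformly Lipschitz in $X$, and $X(x,L)$ has bounded derivatives in $(x,t)$. So (4.2) gives, at $(x_n,L_n)$,
$$|\nabla_{x,t}F|\le C\tau_n,\qquad|F-E(u_n)|\le C\tau_n^2.$$

Kurdyka's theorem [K, Theorem 1] states the following. If $f$ is a positive differentiable definable function on a bounded open set, then there is a positive increasing definable $C^1$ function $\Psi$ such that $|\nabla(\Psi\circ f)|\ge1$ wherever $f$ is small.

Apply it to $|F-E_*|$, in the variables $(x,t)$, on the set where $F\ne E_*$. Near $0$, the derivative $\Psi'$ is monotone and integrable. Hence $|\nabla_{x,t}F|\ge\varphi_1(|F-E_*|)$ on a small box, for some admissible $\varphi_1$. Statement (i) follows with
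$$\varphi(h)=c\min\big(\sqrt h,\ \varphi_1(h/2)\big).\qquad∎$$

## 5. Proofs of Theorems 1 and 2

Let $\Xi$ be the set of limits of $E(u_n)$ along sequences with $E(u_n)\le\Lambda$ and $\|\tau(u_n)\|_{L^2}\to0$.

Suppose $\Xi$ is infinite. Take $E_n\in\Xi$ with $E_n\to E_*$ and $E_n\ne E_*$. We can then choose $u_n$ with
$$0<h_n:=|E(u_n)-E_*|\to0,\qquad\|\tau(u_n)\|_{L^2}\le h_n.$$
Along a subsequence, Proposition 4.2(i) gives $\varphi(h_n)\le h_n$. But an admissible $\varphi$ satisfies $h/\varphi(h)\le\int_0^h1/\varphi\to0$ as $h\to0$. So $\Xi$ is finite.

*Proof of Theorem 1.* The energies in question lie in $\Xi$, so there are finitely many. As $\Lambda$ is arbitrary, the energy is constant along every path of harmonic maps. A sequence in pairwise distinct path components would have a subsequence converging to a bubble tree. This contradicts Proposition 4.2(ii). ∎

*Proof of Theorem 2.* Put $\varphi_0(0)=0$ and, for $h>0$,
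$$\varphi_0(h)=\min\Big(1,\ \inf\big\{\|\tau(u)\|_{L^2}:E(u)\le\Lambda,\ \operatorname{dist}(E(u),\Xi)\ge h\big\}\Big).$$
This function is nondecreasing, and it is positive for $h>0$ by the definition of $\Xi$.

Suppose it is not admissible. Then $\sum2^{-n}/\varphi_0(2^{-n})=\infty$, and in particular $\varphi_0(2^{-n})\to0$. For large $n$, choose $u_n$ with $E(u_n)\le\Lambda$ and
$$\operatorname{dist}(E(u_n),\Xi)\ge2^{-n},\qquad\|\tau(u_n)\|_{L^2}\le2\varphi_0(2^{-n}).$$
By Remark 4.1, some subsequence converges to a bubble tree while the sum over it still diverges. Its limit energy lies in $\Xi$. So Proposition 4.2(i) gives $2\varphi_0(2^{-n})\ge\varphi(2^{-n})$ along this subsequence, with $\varphi$ admissible. But $\sum2^{-n}/\varphi(2^{-n})<\infty$, a contradiction. ∎

## 6. The harmonic map flow

We use the following elementary fact. Let $g\ge0$ be continuous and square integrable, and put $Q(s)=\int_s^\infty g^2$. If $g\ge\varphi(Q)$ for large $s$, with $\varphi$ admissible, then
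$$\int^\infty g\,ds<\infty.\tag{6.1}$$
This holds because $g\le-Q'/\varphi(Q)$ wherever $Q>0$.

*Proof of Theorem 4.* Take $g=\|\partial_tu\|_{L^2}$. Then $Q=E(u(t))-E_\infty$, where $E_\infty=\lim E(u(t))\in\Xi$. For large $t$ we have $Q=\operatorname{dist}(E(u(t)),\Xi)$. Theorem 2 and (6.1) give $\int g<\infty$, so $u(t)$ converges in $L^2$.

For smooth $\chi$ we have $|\frac d{dt}\int\chi\,e(u)|\le C(g^2+g)$. Hence the energy measures converge. By $\epsilon$-regularity [St], the convergence of $u(t)$ is smooth away from the finitely many large atoms of the limit measure. The limit is harmonic, since $g\to0$ along a sequence and isolated singularities are removable. ∎

For Theorem 3 we pass to a Gaussian-weighted inequality by cutting off. This strategy, and the weighted Poincaré estimate below, follow [W2, RWW]. We give the details because our $\varphi$ need not be a power and the domain is curved.

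*Proof of Theorem 3.* Take isothermal coordinates centred at $x_0$. The flow reads $\varrho\,u_t=\tau$, where $\tau$ is the Euclidean tension and $\varrho(0)=1$. Let $\chi$ be a cutoff supported in the chart and equal to $1$ near $0$. Put
$$r=\sqrt{T-t},\quad G=\chi^2e^{-|x|^2/4r^2},\quad V=\frac{x\cdot\nabla u}{2r^2},\quad W(t)=\frac12\int|\nabla u|^2G.$$
Write $\|\cdot\|_G$ for the $L^2$ norm with weight $G$.

**Monotonicity.** Testing $\tau$ against $G\,x\cdot\nabla u$ gives
$$\frac1{8r^4}\int|x|^2|\nabla u|^2G=-\int(\tau-V)\cdot V\,G+O(e^{-c/r^2}).\tag{6.2}$$
Consequently
$$W'=-\int(u_t-V)\cdot(\tau-V)\,G+O\big(e^{-c/r^2}(1+\|u_t\|_{L^2})\big).$$
Since $|u_t-\tau|\le C|x||u_t|$ and $|x|^2G\le Cr^2$, we obtain
$$W'\le-\tfrac12\|\tau-V\|_G^2+Cr^2\big(1+\|u_t\|_{L^2}^2\big).$$
So $W$ has a limit $W_\infty$ as $t\uparrow T$. Put $s=-\log(T-t)$ and $g(s)=r\|\tau-V\|_G+r$. Then
$$Q(s):=\int_s^\infty g^2\le4(W-W_\infty)+Cr^2.\tag{6.3}$$

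**The gradient inequality.** Let $v(y,s)=u(ry,t)$. By (6.2) and Cauchy–Schwarz,
$$r^{-2}\int|x|^2|\nabla u|^2G\le Cg^2.$$
It follows that
$$\big\||y|\nabla v\big\|_{L^2(B_4)}+\|\tau(v)\|_{L^2(B_4)}+\|\partial_sv\|_{L^2(B_4)}\le Cg,\qquad|W-E(v;B_1)|\le Cg^2.\tag{6.4}$$

When $g$ is small, $\epsilon$-regularity shows that $v$ is within $Cg$ of a constant in $H^2(B_3\setminus B_2)$. Cut $v$ off to that constant and project to $\mathcal N$. This gives a map $\tilde v:S^2\to\mathcal N$ with
$$\|\tau(\tilde v)\|_{L^2}\le Cg,\qquad|E(\tilde v)-W|\le Cg^2.$$

Since $g\to0$ along a sequence, $W_\infty$ belongs to the set $\Xi$ of §5 for the domain $S^2$. For large $s$ and small $g$, Theorem 2 therefore gives
$$Cg\ge\varphi\big(|E(\tilde v)-W_\infty|\big).$$
By (6.3), $Q\le4|E(\tilde v)-W_\infty|+Cg^2$. Thus
$$g\ge c\min\big(\sqrt Q,\ \varphi(Q/8)\big).$$
For large $s$ this also holds when $g$ is not small, because $Q\to0$.

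By (6.1), $\int^\infty g\,ds<\infty$. By (6.4), $v(\cdot,s)$ then converges in $L^2(B_4)$, and its limit is a constant $y_0$.

**Continuity.** Let $x\to0$, with $|x|\ge2\sqrt{T-t}$. Since $g$ is integrable, we can choose $t'<t$ such that
$$r'=\sqrt{T-t'}\in\big[\tfrac35|x|,\tfrac23|x|\big]$$
and the value of $g$ at time $t'$ tends to $0$. By (6.4), the energy of $u(t')$ on $B_{3r'}\setminus B_{r'}$ tends to $0$.

By the local energy inequality, the energy on $B_{r'/4}(x)$ at any later time exceeds this by at most
$$C\Big(\int_{t'}^T\|u_t\|_{L^2}^2\Big)^{1/2}=o(1).$$
As $t-t'\ge c\,r'^2$, parabolic $\epsilon$-regularity [St] gives $|\nabla u(t)|\le C/r'$ on $B_{r'/8}(x)$. Moreover,
$$\|u(t)-y_0\|_{L^2(B_{4r'})}\le\|u(t')-y_0\|_{L^2(B_{4r'})}+Cr'\Big(\int_{t'}^T\|u_t\|_{L^2}^2\Big)^{1/2}=o(r').$$
These two bounds imply $u(x,t)\to y_0$. Since $u(t)\to u(T)$ smoothly away from finitely many points, $u(T)$ extends continuously, with value $y_0$ at $x_0$.

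**No necks.** Along the times $t_n$ in the statement, the rescaled maps have bounded energy and tension tending to $0$ in $L^2(B_4)$. We have shown that they converge to $y_0$ in $L^2(B_4)$. The no-neck theorem for almost harmonic maps [QT, LW] gives the last assertion. ∎
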